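# A $C^\infty$ strictly convex outer billiard with an orbit escaping to infinity

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Moser–Neumann problem asks which convex tables have unbounded outer billiard orbits. All previously known examples fail to be $C^2$. We give explicit strictly convex $C^\infty$ examples: a single flat point such as $Y=e^{-1/X^2}$, on an otherwise arbitrary smooth positively curved table, forces some orbit to escape to infinity. We also show that a generic $C^2$ table of everywhere positive curvature has an escaping orbit.

## 1. Introduction

Let $K\subset\mathbb R^2$ be a convex body that is *strictly convex*, meaning that $\partial K$ contains no segment. The outer billiard map $T$ reflects a point $z\notin K$ in the point where a consistently chosen support line from $z$ touches $K$. An orbit *escapes* if $|T^nz|\to\infty$ as $n\to+\infty$.

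**Previous results.** Neumann and Moser [Mo] asked whether orbits can be unbounded.

- All orbits are bounded if $\partial K$ is $C^6$ with positive curvature (Moser [Mo], Douady [Do]). The same holds for quasi-rational polygons; see [GS].
- Unbounded orbits exist for irrational kites (Schwartz [Sc1]) and for the half-disc (Dolgopyat and Fayad [DF]). These tables have corners and segments.
- Boyland [Bo] singled out the strictly convex case as one of the most important open problems of the subject. Schwartz [Sc2, Question 6.9] asked for a strictly convex or a $C^1$ example.
- Sorrentino [So] recently answered Schwartz's question: a Baire generic centrally symmetric strictly convex $C^1$ table has escaping orbits. His tables have purely singular radius-of-curvature measure, so they are not $C^2$.

To my knowledge, no $C^2$ table with an unbounded orbit was known. We settle the problem for $C^\infty$ strictly convex tables.

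**Theorem A.** *Let $K$ be a convex body with $C^\infty$ boundary whose curvature is positive except at one point. Suppose that, in affine coordinates centred at that point, $\partial K$ is locally the graph of*
$$Y=f(X)=b(X)\,|X|^{\kappa}\exp(-|X|^{-m}),\qquad f(0)=0,$$
*where $m\ge2$, $\kappa\in\mathbb R$, and $b$ is smooth and positive. Then $T$ has an escaping orbit.*

**Example.** Put $E(u)=u^2e^{-\lambda/u^2}$ and consider the closed curve
$$u\longmapsto \frac{(u,\,E(u))}{1+E(u)},\qquad u\in\mathbb R\cup\{\infty\}.$$
For $\lambda=0$ it is a circle. *For every $\lambda>0$ its outer billiard has an escaping orbit.*

Indeed, the curve is a projective image of the graph of $E$, and $E''=(2+2\lambda u^{-2}+4\lambda^2u^{-4})e^{-\lambda/u^2}>0$ for $u\ne0$. At $u=\infty$ it is analytic in $v=1/u$, with expansion $(v+O(v^3),\,1-v^2+O(v^4))$. Near $u=0$ it has the form $Y=b(X)X^2e^{-\lambda/X^2}$. So Theorem A applies after rescaling $X$.

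Thus positive curvature cannot be dropped from the Moser–Douady theorem, even at one point. The smoothness hypothesis cannot be lowered to $C^2$ either.

**Theorem B.** *Give the space of tables with $C^2$ boundary of positive curvature the $C^2$ topology on support functions. A residual set of these tables have an escaping orbit.*

Real-analytic tables with a flat point, and positively curved tables of smoothness between $C^2$ and $C^6$, are not treated here.

**Method.** Theorem A uses the standard description of the motion at infinity, which also appears in the proof of Culter's theorem on periodic orbits about polygons, as presented by Tabachnikov [Ta]. Far from the table, $T^2$ follows the dilates $qR$ of a fixed centrally symmetric curve $R$. The flight times between singular directions are linear in $q$, and the orbit is governed by these times modulo 1. Culter chooses them close to integers and closes up an orbit.

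We apply this description to a flat point, which from distance $r$ acts like a side of length about $(\log r)^{-1/m}$. The flight time modulo 1 gives an explicit equation for the circle map induced on any distant invariant curve (§§3–4). Related return maps for tables with a true flat side appear in [DF, Li]. In §5 we show that no circle homeomorphism satisfies the equation. Section 2 turns the absence of invariant curves into an escaping orbit, and §6 proves Theorem B.

Throughout, $c$ and $C$ are positive constants, and $\asymp$ means equality up to a bounded positive factor.

## 2. Invariant graphs and escape

In this section $K$ is any table of the kind considered in Theorem A or B. Put $e(\theta)=(\cos\theta,\sin\theta)$. Let $\gamma(\theta)\in\partial K$ be the point where the counterclockwise unit tangent is $e(\theta)$.

Every exterior point is uniquely $z=\gamma(\theta)-te(\theta)$ with $\theta\in\mathbb R/2\pi\mathbb Z$ and $t>0$, and then $Tz=\gamma(\theta)+te(\theta)$. We lift the homeomorphism $T$ to $(\theta,t)\mapsto(\theta',t')$ with $\theta<\theta'<\theta+\pi$. Then
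$$te(\theta)+t'e(\theta')=\gamma(\theta')-\gamma(\theta).\tag{1}$$
The number $\pi-(\theta'-\theta)$ is the angle under which $K$ is seen from $Tz$. Hence
$$|t'-t|\le\operatorname{diam}K,\qquad \pi-(\theta'-\theta)\asymp\frac1{1+t}.\tag{2}$$

Let $S(\theta,\theta')$ be the area between $K$ and the two tangent segments. This is the usual generating function (see [Bo]). Since the area element is $t\,dt\,d\theta$, the function $S$ is $C^1$ for $0<\theta'-\theta<\pi$, and
$$\partial_1S=-t^2/2,\qquad \partial_2S=t'^2/2.$$
The function $-\partial_1S(\theta,\cdot)$ is strictly increasing; this is the *twist property*. Uniformly in $\theta$, we have $S=o(\theta'-\theta)$ as $\theta'-\theta\to0$, and $S\to\infty$ as $\theta'-\theta\to\pi$. We set $S(\theta,\theta)=0$ and write $p=t^2/2$.

An *invariant graph* is a $T$-invariant curve $t=t(\theta)$ with $t(\cdot)$ continuous, positive and $2\pi$-periodic. On it, $T$ acts by an increasing homeomorphism $G:\theta\mapsto\theta'$ with $G(\theta+2\pi)=G(\theta)+2\pi$.

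**Lemma 1.** *For every $R$ there are $n$ and $R'$ with the following property. If two orbit segments $(\theta_j,t_j)$ and $(\tilde\theta_j,\tilde t_j)$, $-n\le j\le0$, satisfy $|\theta_j-\tilde\theta_j|\le2\pi$ for all $j$, and $t_0\le R$, then $\tilde t_0\le R'$.*

*Proof.* The sums $\sum(\pi-(\theta_{j+1}-\theta_j))$ for the two segments differ by at most $4\pi$. By (2) and the divergence of the harmonic series, we can fix $n$ so that the first sum exceeds $5\pi$. By (2), the second sum is less than $\pi$ if $\tilde t_0$ is large enough. ∎

In particular, if $\max t$ is large on an invariant graph, so is $\min t$.

The next statement is a form of the Birkhoff–Mather instability principle [Ma2]; see also [So]. Our map need not be differentiable, so we give a proof. It adapts Bernard's method of pseudographs [Be].

**Proposition 2.** *Suppose that, for some $R_0$, no invariant graph contains a point with $t\ge R_0$. Then $T$ has an escaping orbit.*

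*Proof.* Let $\mathcal U$ consist of the continuous functions $u:\mathbb R\to\mathbb R$ such that $u(\theta+2\pi)-u(\theta)$ is a constant $c(u)$ and the difference quotients of $u$ have a positive lower bound. Define
$$\mathcal Lu(\theta)=\min_{\theta-\pi<\alpha\le\theta}\,[u(\alpha)+S(\alpha,\theta)].$$
Minimizers $\alpha$ exist. They satisfy $\alpha<\theta$ and $S(\alpha,\theta)\le c(u)$. The operator $\mathcal L$ is continuous for locally uniform convergence, and limits of minimizers are minimizers. Let $\mathcal M(u)$ be the closed periodic set of all $\alpha$ that are minimizers for some $\theta$.

As $(\alpha,\theta)$ ranges over the minimizing pairs, the points $(\theta,p)$ with $p=\partial_2S(\alpha,\theta)$ form a compact subset $\Gamma(u)$ of the cylinder $\{p>0\}$. The function $u(\alpha)+S(\alpha,\cdot)$ touches $\mathcal Lu$ from above at $\theta$. Therefore:

(∗) All difference quotients of $\mathcal Lu$ lie between the minimum and the maximum of $p$ on $\Gamma(u)$.

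In particular $\mathcal Lu\in\mathcal U$. Also $c(\mathcal Lu)=c(u)$.

Call $\psi$ *admissible for $u$, of size $\delta\in[0,1]$*, if $\psi$ is continuous and nondecreasing, $\psi(\theta+2\pi)=\psi(\theta)+\delta$, and $\psi$ is constant near each point of $\mathcal M(u+\psi)$. The zero function is admissible. Let $\delta(u)$ be the supremum of the admissible sizes.

Start from $u_0(\theta)=c_0\theta/2\pi$, with $c_0$ to be chosen. Given $u_n$, pick an admissible $\psi_n$ of size at least $\delta(u_n)/2$, and set
$$u_{n+1}=\mathcal L(u_n+\psi_n),\qquad\Gamma_{n+1}=\Gamma(u_n+\psi_n),\qquad c_n=c(u_n).$$
The sequence $c_n$ is nondecreasing.

*Step 1: chains of minimizers are ordered orbits.* Given $\theta_n$, choose successively a minimizer $\theta_k$ of $u_k+\psi_k+S(\cdot,\theta_{k+1})$, for $k=n-1,\dots,0$.

Let $1\le k<n$. Near $\theta_k$ the function $\psi_k$ is constant, and $S(\theta_{k-1},\cdot)+\text{const}$ touches $u_k$ from above at $\theta_k$. So $S(\theta_{k-1},\cdot)+S(\cdot,\theta_{k+1})$ has a local minimum there, and
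$$\partial_2S(\theta_{k-1},\theta_k)=-\partial_1S(\theta_k,\theta_{k+1}).$$
Thus the chain is an orbit, and $T^{-1}\Gamma_{k+1}\subset\Gamma_k$. The identity holds for every choice of the minimizer $\theta_{k-1}$. By the twist property, $\theta_k$ therefore determines $\theta_{k+1}$.

If $\tilde\alpha<\alpha<\theta<\tilde\theta<\tilde\alpha+\pi$, the twist property gives
$$S(\alpha,\theta)+S(\tilde\alpha,\tilde\theta)>S(\tilde\alpha,\theta)+S(\alpha,\tilde\theta),$$
so $(\alpha,\theta)$ and $(\tilde\alpha,\tilde\theta)$ cannot both be minimizing. Hence $\theta_n<\tilde\theta_n$ implies $\theta_k<\tilde\theta_k$ for $1\le k\le n$.

Any two points of $\Gamma_n$ have lifts with $|\theta_n-\tilde\theta_n|<2\pi$, and this inequality persists along their chains. By (∗), $c_n\le2\pi\max_{\Gamma_n}p$. Lemma 1 now gives, for every $R$, numbers $n(R)$ and $C(R)$ such that
$$n>n(R)\ \text{ and }\ c_n>C(R)\quad\Longrightarrow\quad\Gamma_n\subset\{t>R\}.\tag{3}$$
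These numbers do not depend on $c_0$. Fix $c_0>\max(C(1),\pi R_0^2)$.

*Step 2: $c_n\to\infty$.* Suppose not. Then $\delta(u_n)\to0$, and $S$ is uniformly bounded on all minimizing pairs. Together with (3), this puts the sets $\Gamma_n$, for large $n$, in a fixed compact annulus.

By (∗), the limit points of the sequence $u_n$ modulo constants form a nonempty compact set $\Omega\subset\mathcal U/\mathbb R$. The sizes of the $\psi_n$ tend to zero, so $\mathcal L\Omega=\Omega$.

Every $u\in\Omega$ has $\mathcal M(u)=\mathbb R$. Otherwise some nondegenerate closed interval $I$ misses $\mathcal M(u)$. Take a function $\psi$ of small positive size that is locally constant outside $I+2\pi\mathbb Z$. Limits of minimizers are minimizers, so $\psi$ is admissible for all functions near $u$. This contradicts $\delta(u_n)\to0$.

So, for $u\in\Omega$, every $\theta$ is a minimizer for some $\theta'$, and $-S(\cdot,\theta')+\text{const}$ touches $u$ from below at $\theta$. Since $u\in\mathcal L\Omega$, a $C^1$ function also touches $u$ from above there. Hence every $u\in\Omega$ is differentiable, with
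$$u'(\theta)=-\partial_1S(\theta,\theta'),\qquad(\mathcal Lu)'(\theta')=\partial_2S(\theta,\theta').$$
Thus $T$ maps the graph $p=u'$ onto the graph $p=(\mathcal Lu)'$. It maps the region below the first graph onto the region below the second.

Because limits of minimizers are minimizers, $u'(\theta)$ is jointly continuous in $(u,\theta)$. So $P=\max_{u\in\Omega}u'$ is continuous. The region $\{p\le P(\theta)\}$ is invariant, so $p=P(\theta)$ is an invariant graph. But $\max P\ge c_0/2\pi>R_0^2/2$, contrary to the hypothesis.

*Step 3.* The nonempty compact sets $T^{-n}\Gamma_n$ decrease, so they have a common point $z$. Then $T^nz\in\Gamma_n$ for all $n\ge1$. By (3) and Step 2, this orbit escapes. ∎

## 3. Flight times

In §§3–5, $K$ is as in Theorem A. Outer billiards commute with orientation-preserving affine maps, and the hypothesis is invariant under $X\mapsto-X$ and under scaling of $Y$. So we may use $(X,Y)$ as Euclidean coordinates and assume
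$$\gamma(0)=(0,0),\qquad\gamma(\pi)=(X_*,1).$$

**The flat point.** Let $s=(f')^{-1}$ near $0$. It is continuous and increasing, and $s(0)=0$. Put $\mu=1/m\le1/2$ and $\ell=\log(1/|u|)$. As $u\to0$,
$$|s(u)|\sim\ell^{-\mu},\quad s'(u)\sim\frac{\mu\ell^{-\mu-1}}{|u|},\quad |s''(u)|\sim\frac{\mu\ell^{-\mu-1}}{u^2},\quad s'''(u)\sim\frac{2\mu\ell^{-\mu-1}}{|u|^3}.\tag{4}$$

To check this for $u=f'(X)>0$, write $\ell=X^{-m}+h(X)$. The form of $f$ gives $h=O(|\log X|)$ and $h^{(k)}=O(X^{-k})$ for $k\ge1$. Inverting, we get $X\sim\ell^{-\mu}$, $dX/d\ell\sim-\mu\ell^{-\mu-1}$, and $d^kX/d\ell^k=O(\ell^{-\mu-k})$ for $k=2,3$. The chain rule gives (4). For $u<0$, apply this to $f(-X)$.

Near $\theta=0$ we have $\gamma(\theta)=(s(u),f(s(u)))$ with $u=\tan\theta$. Elsewhere $\gamma$ is smooth. Hence $|\gamma^{(k)}(\theta)|\le C|\sin\theta|^{-k}$ for $k=1,2$.

Extend $\gamma$ to nonzero vectors by $\gamma(te(\theta))=\gamma(\theta)$ for $t>0$. If $d(v)$ is the distance from $v$ to the $X$-axis, then
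$$\|D^k\gamma(v)\|\le C\,d(v)^{-k},\qquad k=1,2.\tag{5}$$

**The motion at infinity.** Put
$$V(v)=\gamma(v)-\gamma(-v),\qquad H(v)=\max_{z,z'\in K}\det(z-z',v)=\det(V(v),v).$$
The maximizer is unique, so the norm $H$ is $C^1$ off the origin and $dH_v=\det(V(v),\cdot)$. Its level sets are the curves $qR$ of [Ta]. Define
$$w(\varphi)=H(e(\varphi)),\qquad A(\varphi)=\int_0^\varphi w^{-2},\qquad A_0=A(\pi).$$
The width $w$ is $\pi$-periodic and $w(0)=1$. For a vector $v$ with a chosen argument $\varphi$, set
$$\tau(v)=H(v)A(\varphi).$$
Along $\dot v=V(v)$ we have $\dot H=0$ and $\dot\varphi=-w^2/H$, so $\dot\tau=-1$. Both $H$ and $\tau$ have bounded gradient for $|\varphi|\le3\pi$.

To an orbit $(\theta_j,t_j)$ we associate the vectors $v_j=(-1)^jt_je(\theta_j)$, with the strictly decreasing arguments $\varphi_j=\theta_j-j\pi$. Put $V_j(v)=\gamma(v)$ for even $j$ and $V_j(v)=-\gamma(-v)$ for odd $j$. Then $V_j+V_{j+1}=V$, and (1) becomes
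$$v_{j+1}-v_j=V_j(v_j)+V_{j+1}(v_{j+1}).\tag{6}$$

**Lemma 3.** *Let $|\theta_0|\le1$ and let $t_0$ be large. On the interval of indices where $|\varphi_j|\le2\pi$, the quantities $H(v_j)$ and $\tau(v_j)+j$ vary by $O(1)$. On any subinterval where $\operatorname{dist}(\varphi_j,\pi\mathbb Z)\ge D/t_0$, with $D\ge1$, they vary by $O(1/D)$.*

*Proof.* Suppose first that $d_j=d(v_j)$ is large. Evaluate $V$ and all derivatives at $v_j$. By (5) and (6),
$$v_{j+1}=v_j+V+O(d_j^{-1}),\qquad v_{j+2}=v_j+2V+O(d_j^{-1}).$$
Expanding once more,
$$v_{j+2}-v_j=V_j(v_j)+2V_{j+1}(v_{j+1})+V_j(v_{j+2})=2V+2\,DV\cdot V+O(d_j^{-2}).$$
So one step agrees with the time-1 flow of $V$ up to $O(d_j^{-1})$, and two steps agree with the time-2 flow up to $O(d_j^{-2})$.

Consequently both quantities change by $O((1+d_j)^{-1})$ in one step and by $O((1+d_j)^{-2})$ in two steps. These bounds also hold when $d_j$ is bounded, because the steps are bounded.

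As long as $H(v_j)/H(v_0)\in[1/2,2]$, (2) gives $\varphi_j-\varphi_{j+1}\asymp1/t_0$. So for each integer $k\ge0$, only $O(1)$ indices satisfy $t_0\operatorname{dist}(\varphi_j,\pi\mathbb Z)\in[k,k+1)$, and they have $1+d_j\asymp1+k$. Summing over double steps, with at most one single step, gives both estimates. The first estimate shows inductively that $H(v_j)/H(v_0)$ stays in $[1/2,2]$. ∎

## 4. The circle map of a distant invariant graph

Suppose that Theorem A fails. By Proposition 2 and Lemma 1, there are invariant graphs with $\min t$ arbitrarily large. Take one, and put
$$r=t(0),\qquad L=\log r,\qquad M=\lceil L^3\rceil,\qquad\zeta=L^{-3}.$$
All constants below are independent of the graph, and $o(1)$ refers to $r\to\infty$.

The homeomorphism $F=G^2-2\pi$ satisfies $F(\theta)<\theta$ and commutes with $G$. Let $\chi:\mathbb R\to\mathbb R$ be the increasing homeomorphism that maps $I=[0,F^{-1}(0)]$ linearly onto $[0,1]$ and satisfies $\chi\circ F=\chi-1$. Then
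$$g=\chi\circ G\circ\chi^{-1}$$
is an increasing homeomorphism with $g(x+1)=g(x)+1$. Modulo 1, it records the phases of successive passages of an orbit by the flat point.

**Proposition 4.** *There are a number $\varepsilon\asymp L^{-\mu}$ and an increasing function $\Psi$ on $[-1,1]$ such that*
$$g(x)+g^{-1}(x)=(2-\varepsilon)x+\Psi(x)+O(\zeta)\qquad\text{for }\zeta\le|x|\le1-\zeta.\tag{7}$$
*Moreover $\Psi(\zeta)-\Psi(-\zeta)\ge c\varepsilon$. With $a=\varepsilon/L$, we have on $[\zeta,1-\zeta]$*
$$0<\Psi'(x)\le\frac{Ca\log L}{\operatorname{dist}(x,\mathbb Z)},\qquad\Psi'''(x)\ge ca.\tag{8}$$

*Proof.* All orbits in this proof lie on the graph.

*Step 1: $t=r+O(1)$ on $I$.* By (2), $|I|=O(1/r)$. For $\theta_0\in I$, let $k$ be the first integer with $\varphi_{2k}=F^k(\theta_0)\le-\pi$. Since $F$ is increasing, $k$ varies by at most 1 over $I$. We have $\varphi_{2k}=-\pi+O(1/t_0)$, so Lemma 3 gives
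$$2k=H(v_0)\,(A(\theta_0)+A_0)+O(1)=A_0\,t(\theta_0)\,(1+O(1/r))+O(1).$$
Comparison with $\theta_0=0$ proves the claim.

*Step 2: coordinates near the flat direction.* Consider the zone $|\chi(\theta)|\le2M$. By Step 1 and (2), in this zone $t(\theta)=r+O(M)$ and $\theta=O(M/r)$. For any angle $\theta=O(M/r)$,
$$\gamma(\theta)=(s(\tan\theta),0)+O(M/r),\qquad\gamma(\theta+\pi)=(X_*,1)+O(M/r).\tag{9}$$
Here we used $0\le f(s(u))\le us(u)$, which follows from convexity.

Put $u_k=\tan\varphi_{2k}$. For $\varphi_{2k}$ in the zone, (6) and (9) give
$$v_{2k+2}-v_{2k}=\big(s(u_k)+s(u_{k+1})-2X_*,\ -2\big)+O(M/r).\tag{10}$$
The second coordinate of $v_{2k}$ is $r\varphi_{2k}+O(M^2/r)$. Hence $r(\theta-F(\theta))=2+O(M^2/r)$ in the zone. Starting from $I$ and summing, we get $r\theta=2\chi(\theta)+O(M^3/r)$. It follows that, in the zone and with $t=t(\theta)$,
$$r\tan\theta,\quad t\sin\theta,\quad H(te(\theta))A(\theta)\qquad\text{all equal}\quad2\chi(\theta)+O(r^{-1/2}).\tag{11}$$

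*Step 3: the two flights.* Fix $x$ with $\zeta\le|x|\le1-\zeta$, and take the orbit with $\chi(\theta_0)=x$. The definitions give
$$\chi(\varphi_{2k})=x-k,\qquad\chi(\varphi_{2k+1}+\pi)=g(x)-k,\qquad\chi(\varphi_{-2k-1}-\pi)=g^{-1}(x)+k.$$
Choose $k$ with $g(x)-k\in[M,M+1)$. By (11) and $A(\varphi+\pi)=A(\varphi)+A_0$,
$$\tau(v_{2M})+2M=2x+O(r^{-1/2}),$$
$$\tau(v_{2k+1})+2k+1=2g(x)+1-A_0H(v_{2k+1})+O(r^{-1/2}).$$
For $2M\le j\le2k+1$ we have $\operatorname{dist}(\varphi_j,\pi\mathbb Z)\ge M/r$. So Lemma 3 gives the flight time
$$g(x)-x=\tfrac12\big(A_0H(v_{2M})-1\big)+O(1/M).\tag{12}$$

For the preceding flight, choose $k$ with $g^{-1}(x)+k\in(-M-1,-M]$. Up to $O(r^{-1/2})$, the quantity $\tau(v_j)+j$ equals $2g^{-1}(x)-1+A_0H(v_j)$ at $j=-2k-1$, and equals $2x$ at $j=-2M$. Hence
$$x-g^{-1}(x)=\tfrac12\big(A_0H(v_{-2M})-1\big)+O(1/M).\tag{13}$$

*Step 4: crossing the zone.* Put $\sigma(y)=s(2y/r)$. It is increasing and vanishes at $0$. By (4), uniformly for $\zeta/2\le|y|\le2M$,
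$$|\sigma(y)|\asymp L^{-\mu},\qquad\sigma'(y)\asymp\frac{L^{-\mu-1}}{|y|},\qquad\sigma'''(y)\asymp\frac{L^{-\mu-1}}{|y|^3}.\tag{14}$$

Let $-M\le k<M$ and $0\le\lambda\le1$. By (11), the vector $(1-\lambda)v_{2k}+\lambda v_{2k+2}$ has slope
$$u(\lambda)=\tfrac2r\big(x-k-\lambda+O(r^{-1/2})\big).$$
By (9), at this vector $V=(s(u(\lambda))-X_*,-1)+O(M/r)$. Integrate $dH=\det(V,\cdot)$ along the segment, using (10). The terms containing $X_*$ cancel, and we obtain
$$\begin{aligned}H(v_{2k+2})-H(v_{2k})&=s(u_k)+s(u_{k+1})-2\int_0^1s(u(\lambda))\,d\lambda+O(M/r)\\&=\sigma(x-k)+\sigma(x-k-1)-2\int_{x-k-1}^{x-k}\sigma+O(r^{-1/2}/\zeta).\end{aligned}$$
In the second line, the two point values are estimated by (14) and $\operatorname{dist}(x,\mathbb Z)\ge\zeta$. For the integral, monotonicity puts the integrand between the two functions $\sigma(x-k-\lambda\pm Cr^{-1/2})$. Their integrals differ by $O(r^{-1/2})$ because $\sigma$ is bounded.

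Sum over $k$ and use (12) and (13):
$$g(x)+g^{-1}(x)-2x=A_0\Big[\sum_{|k|\le M}\sigma(x+k)-\frac{\sigma(x+M)+\sigma(x-M)}2-\int_{x-M}^{x+M}\sigma\Big]+O(1/M).$$
Within distance 1 of $\pm M$ we have $\sigma'=O(1/M)$. So, up to $O(1/M)$, the middle term is constant and the integral equals $\text{const}+x(\sigma(M)-\sigma(-M))$. This proves (7) with
$$\varepsilon=A_0\big(\sigma(M)-\sigma(-M)\big),\qquad\Psi(x)=A_0\sum_{|k|\le M}\sigma(x+k)+\text{const}.$$

The remaining assertions follow from (14). The bound on $\Psi'$ is a harmonic sum. For the two lower bounds, every term is positive and the term $k=0$ suffices. ∎

## 5. No circle homeomorphism satisfies (7)

The linear part of (7) is elliptic, so orbits that leave a tiny neighbourhood of $0$ refocus. To avoid crossing, they must refocus in a tiny neighbourhood of an integer. We show that $\Psi'''>0$ makes such sharp focusing impossible.

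Put $N=\varepsilon^{-1/2}$ and $\beta=a\log^2L$. Then
$$N\to\infty,\qquad N\le CL^{1/4},\qquad a=\frac1{N^2L}.\tag{15}$$
By (8), the total increase of $\Psi$ on $[\zeta,1-\zeta]$ is $O(\beta)$.

**Step 1: a return interval.** Let $Z=[-\zeta,\zeta]$. Subtracting (7) at $-\zeta$ from (7) at $\zeta$ gives $|gZ|+|g^{-1}Z|\ge c\varepsilon$. From now on we use only Proposition 4, which is symmetric in $g$ and $g^{-1}$. So we may assume $|gZ|\ge c\varepsilon$.

Regard $Z$ as an arc of $\mathbb R/\mathbb Z$. For each of its two endpoints, mark the first point of its backward orbit that lies in $\operatorname{int}Z$, if there is one. The marks cut $\operatorname{int}Z$ into at most three open intervals. One of them, $B$, satisfies
$$h:=|gB|\ge cN^{-2}.$$

Let $q\ge1$ be the first time at which $g^qB$ meets $\operatorname{int}Z$, allowing $q=\infty$. We need three facts.

- If $q<\infty$, then $g^qB\subset Z$ modulo 1. Otherwise $g^qB$ contains an endpoint of $Z$, whose $q$-th preimage would be a marked point of $B$.
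- For $0<j<q$, the lifted interval $g^j\overline B$ lies in $k_j+[\zeta,1-\zeta]$ for some integer $k_j$.
- The arcs $g^jB$, $0<j<q$, are pairwise disjoint modulo 1. An intersection would give a return of $B$ to itself before time $q$.

**Step 2: linear approximation.** Let $x_1(u)$, $0\le u\le1$, be the increasing affine parametrization of $g\overline B$. Put
$$x_j(u)=g^{j-1}(x_1(u)),\qquad y_j(u)=x_j(u)-x_j(0),\qquad\Psi_j(x)=\Psi(x-k_j).$$
Then $y_0=O(\zeta)$, $y_1=uh$, and $y_j(1)>0$ for all $j$. For $0<j<q$, equation (7) gives
$$y_{j+1}-(2-\varepsilon)y_j+y_{j-1}=\Psi_j(x_j(u))-\Psi_j(x_j(0))+O(\zeta).$$

Write $2-\varepsilon=2\cos\omega$, with $\omega\sim1/N$, and let $U_j=\sin(j\omega)/\sin\omega=O(N)$. Solving the recurrence gives, for $1\le j\le\min(q,2\pi/\omega)$,
$$y_j(u)=uhU_j+\sum_{i=1}^{j-1}U_{j-i}\big[\Psi_i(x_i(u))-\Psi_i(x_i(0))\big]+O(N^2\zeta).\tag{16}$$
The brackets are nonnegative. By the disjointness in Step 1, their sum is $O(\beta)$. By (15), $N^2\zeta=o(N\beta)$ and $N\beta/h=O(N\log^2L/L)=o(1)$. Therefore, uniformly in $j$ and $u$,
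$$y_j(u)=uhU_j+O(N\beta)=h\big(uU_j+o(1)\big).\tag{17}$$

The integer $j_*$ with $j_*\omega\in[\pi+\omega,\pi+2\omega)$ has $U_{j_*}\le-1$. Since $y_{j_*}(1)>0$, (17) forces $q<j_*$. Thus $q$ is finite, and Step 1 gives
$$y_q(u)=O(\zeta)\qquad(0\le u\le1).\tag{18}$$

Now (17) and (18) give $U_q=o(1)$. Since $\omega\le q\omega<\pi+\omega$, this means $q\omega=\pi+o(\omega)$. Consequently
$$U_j\ge\tfrac12\ \text{ and }\ U_{q-j}\asymp U_j\quad(0<j<q),\qquad\sum_{j=1}^{q-1}U_j^4\asymp N^5.\tag{19}$$

**Step 3: the third difference.** For a function $y$ of $u$, let
$$\Delta y=y(4/5)-3y(3/5)+3y(2/5)-y(1/5).$$
This operator annihilates affine functions.

Let $0<j<q$ and $u\in[1/5,4/5]$, and put $\bar x_j(u)=x_j(0)+uhU_j$. By (17) and (19), both $x_j(u)$ and $\bar x_j(u)$ lie in $g^jB$ at distance at least $hU_j/10$ from its endpoints. Hence they are at least that far from the integers. They differ by $O(N\beta)$, so the first bound in (8) gives
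$$\Psi_j(x_j(u))=\Psi_j(\bar x_j(u))+O\Big(\frac{N\beta^2}{hU_j}\Big).$$
Since $\bar x_j$ is affine in $u$, the second bound in (8) gives
$$\Delta(\Psi_j\circ\bar x_j)\ge ca\,(hU_j)^3.$$

Apply $\Delta$ to (16) with $j=q$. Using (19), $q=O(N)$ and $h\ge cN^{-2}$, we get
$$\Delta y_q\ \ge\ cah^3N^5-\frac{CN^2\beta^2}h-CN^2\zeta\ \ge\ \frac{ca}N-CN^4\beta^2-CN^2\zeta.$$
By (15),
$$\frac aN=\frac1{N^3L}\ge cL^{-7/4},\qquad N^4\beta^2=L^{-2}\log^4L,\qquad N^2\zeta=O(L^{-5/2}).$$
So $\Delta y_q\ge cL^{-7/4}$ for large $r$. But (18) gives $\Delta y_q=O(L^{-3})$. This contradiction proves Theorem A. ∎

## 6. Proof of Theorem B

We combine the second variation argument of Mather [Ma1] with narrow perturbations, in the spirit of Takens [Tk] and Herman [He].

The tables in question correspond to the support functions $h\in C^2(\mathbb R/2\pi\mathbb Z)$ with $\rho=h+h''>0$. These form an open subset of a Banach space. We index $h$ by the tangent direction, so that $\gamma'=\rho e$.

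Let $\mathcal E_R$ be the set of tables having an invariant graph in $\{1/R\le t\le R\}$. By Proposition 2, it suffices to prove that $\mathcal E_R$ is closed and nowhere dense for every positive integer $R$.

**Compactness.** Differentiating (1) gives, with $\alpha=\theta'-\theta$,
$$S_{11}=t\rho(\theta)-t^2\cot\alpha,\qquad S_{22}=t'\rho(\theta')-t'^2\cot\alpha,\qquad S_{12}=-\frac{tt'}{\sin\alpha}<0.\tag{20}$$
In particular, $T$ is a $C^1$ diffeomorphism in the coordinates $(\theta,t)$.

On an invariant graph $p=P(\theta)$, monotonicity of $G$ gives, for $\tilde\theta$ slightly larger than $\theta$,
$$-\partial_1S(\tilde\theta,G\theta)\le P(\tilde\theta)\le\partial_2S(G^{-1}\theta,\tilde\theta).$$
Both bounds equal $P(\theta)$ at $\tilde\theta=\theta$. So $P$ is Lipschitz, and hence so are $G$ and $G^{-1}$.

Suppose that tables $h_k\in\mathcal E_R$ converge in $C^1$ to a table $h$, with $\rho_k$ uniformly bounded. On their graphs, $\alpha$ stays in a compact subset of $(0,\pi)$. By (20), the graphs are uniformly Lipschitz. The maps $T_k^{\pm1}$ converge locally uniformly, so a subsequence of the graphs converges to an invariant graph of $h$. In particular, $\mathcal E_R$ is closed.

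**The second variation.** For an orbit on an invariant graph and a finitely supported sequence $\xi$, put
$$Q(\xi)=\sum_j\big(S_{11}\xi_j^2+2S_{12}\xi_j\xi_{j+1}+S_{22}\xi_{j+1}^2\big),$$
with the derivatives evaluated at $(\theta_j,\theta_{j+1})$.

For almost every $\theta_0$, all the derivatives $J_j=(G^j)'(\theta_0)$ exist and are positive, with $J_{j+1}\asymp J_j$. Differentiate the identity $\partial_2S(\theta_{j-1},\theta_j)+\partial_1S(\theta_j,\theta_{j+1})=0$ with respect to $\theta_0$ and sum by parts. For $\xi_j=z_jJ_j$ this gives
$$Q(\xi)=\sum_jb_j(z_{j+1}-z_j)^2,\qquad b_j=|S_{12}|J_jJ_{j+1}.\tag{21}$$
So $Q\ge0$ for almost every orbit on the graph, and by continuity for every orbit on it.

Next, $\int_0^{2\pi}J_j\,d\theta_0=2\pi$. By Fatou's lemma, for almost every $\theta_0$ the lower limits of $J_j$ as $j\to+\infty$ and as $j\to-\infty$ are finite. For such $\theta_0$ the series $\sum1/b_j$ diverges in both directions.

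Take $z_0=1$ and $z_j=0$ for $|j|\ge n$, with increments on each side proportional to $1/b_j$. Then (21) equals
$$\Big(\sum_{0\le j<n}1/b_j\Big)^{-1}+\Big(\sum_{-n\le j<0}1/b_j\Big)^{-1},$$
which tends to zero. Thus *every invariant graph carries an orbit with $\inf\{Q(\xi):\xi_0=1\}=0$.*

**The perturbation.** Fix a table $h$ and a number $0<\eta<\min\rho$. For $k\ge2$, choose a continuous $2\pi/k$-periodic function $\psi_k$ with $0\le\psi_k\le1$, $\psi_k(0)=1$ and $\int_0^{2\pi}\psi_k\to0$. It has no first harmonics, so
$$h_k(\theta)=h(\theta)-\eta\int_0^\theta\sin(\theta-\alpha)\,\psi_k(\alpha)\,d\alpha$$
is $2\pi$-periodic. We have $\rho_k=\rho-\eta\psi_k>0$. Moreover $h_k\to h$ in $C^1$, and $\|h_k-h\|_{C^2}\le2\eta$ for large $k$.

Suppose that $h_k\in\mathcal E_R$ for all large $k$. Along a subsequence, their graphs converge to an invariant graph of $h$. On it, choose an orbit and a finitely supported $\xi$ with $\xi_0=1$ and $Q(\xi)<\eta/R$.

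Approximate this orbit by orbits on the graphs of $h_k$ whose initial angles lie in $(2\pi/k)\mathbb Z$. Let $Q_k$ be their second variations. By (20), $\rho$ enters $Q$ only through the terms $2t_j\rho(\theta_j)\xi_j^2$, and all other terms converge. We have $\rho_k\le\rho$ everywhere, and $\rho_k=\rho-\eta$ at the initial angle. Hence
$$\limsup_kQ_k(\xi)\le Q(\xi)-2\eta t_0<0.$$
This contradicts $Q_k\ge0$. Since $\eta$ was arbitrarily small, $\mathcal E_R$ is nowhere dense. ∎
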